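\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{thm}{Theorem}

\def\G{\mathcal{G}}
\def\mcC{\mathcal{C}}
\def\mcE{\mathcal{E}}
\def\mcF{\mathcal{F}}
\def\eps{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\begin{document}
\title[Diffusions on overlapping Sierpinski gaskets]{Sub-Gaussian diffusions on overlapping Sierpinski gaskets and on quasiconvex doubling spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 28A80; Secondary 31C25, 60J60}
\keywords{overlapping Sierpinski gasket, doubling spaces, Dirichlet forms, heat kernel estimates}

\begin{abstract}
We construct strongly local regular Dirichlet forms with two-sided sub-Gaussian heat kernel estimates on all overlapping Sierpinski gaskets, with no condition on the overlaps. More generally, a compact metric space carries such a form, for some doubling measure, if and only if it is doubling and quasiconvex. Every walk dimension $\beta>2$ then occurs. Lastly, we show that the measure cannot in general be the Hausdorff measure, as it is on the golden ratio gasket, even when the gasket is of finite type.
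\end{abstract}
\maketitle

\section{Introduction}
Let $q_0,q_1,q_2$ be the vertices of an equilateral triangle $\Delta$, and consider the maps
\[F_i(x)=\rho_i(x-q_i)+q_i,\qquad 0<\rho_i<1,\qquad \rho_i+\rho_j\geq1\ \text{ for } i\neq j.\]
We call their invariant set an \emph{overlapping Sierpinski gasket}. For $1/2\leq\rho<1$, we write $\G_\rho$ for the gasket with ratios $(1-\rho,\rho,\rho)$.

For $\rho=(\sqrt5-1)/2$, Cao and Qiu \cite{CQ} constructed a self-similar resistance form on $\G_\rho$, proved its uniqueness, and obtained sub-Gaussian heat kernel estimates with respect to the Hausdorff measure. They noted that their method extends to the roots of $x^n-2x+1$, $n\geq4$. There are two difficulties in going further.

First, at these parameters the overlap is a single copy of the gasket, and this yields an infinite family of cells that meet only at vertices. In general the copies may overlap in infinitely many patterns. Even the golden gasket of Broomhead, Montaldi and Sidorov \cite{BMS}, whose three ratios equal $(\sqrt5-1)/2$, is not covered by \cite{CQ}.

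Second, the constructions on infinitely ramified sets \cite{BB,KZ,Ki2,CQ3} require resistances to scale at one rate in all places and directions. This is usually derived from symmetry, and it can fail, as a carpet of Cao and Qiu shows \cite{CQ2}.

Instead of using one rate, we choose the conductances place by place and scale by scale. Let $\mu$ be a doubling measure on a compact metric space $(X,d)$, and let $\beta>1$. We say that a strongly local regular Dirichlet form on $L^2(X,\mu)$ satisfies $\mathrm{HK}(\beta)$ if it has a continuous transition density such that, for all $t>0$ and $x,y\in X$,
\[\frac{c_1e^{-c_2(d(x,y)^\beta/t)^{1/(\beta-1)}}}{\mu(B(x,t^{1/\beta}))}\leq p(t,x,y)\leq \frac{c_3e^{-c_4(d(x,y)^\beta/t)^{1/(\beta-1)}}}{\mu(B(x,t^{1/\beta}))}.\]

\begin{thm}\label{thmA}
For a compact metric space $(X,d)$ with more than one point, the following are equivalent.

(a). $X$ is doubling and quasiconvex.

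(b). For every $\beta>2$, there are a doubling measure $\mu$ and a strongly local regular Dirichlet form on $L^2(X,\mu)$ satisfying $\mathrm{HK}(\beta)$.

(c). Such a measure and form exist for some $\beta\geq2$.

\noindent Every overlapping Sierpinski gasket has these properties. If $X$ has these properties and its Assouad dimension is less than $2$, then the form in (b) can be taken to be a resistance form, with resistance metric
\[R(x,y)\asymp \frac{d(x,y)^\beta}{\mu(B(x,d(x,y)))},\qquad x\neq y.\]
\end{thm}

The range $\beta>2$ is optimal: $\beta<2$ never occurs, and $\beta=2$ is impossible on some of these spaces (Section 7).

In \cite{CQ} the measure is Ahlfors regular, that is, $\mu(B(x,r))\asymp r^\alpha$ for $r\leq1$, and the volume factor is $t^{-\alpha/\beta}$. Conversely, an estimate with this factor forces Ahlfors regularity \cite{GHL03}. One would like to keep this form of the estimate for all $\rho$, or at least for all gaskets of finite type. Both statements are false.

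\begin{thm}\label{thmB}
Let $1/2<\rho<1$. Suppose that $1/\rho$ is not a Pisot number, or that it is the real root of $x^3=x+1$. Then $\mathrm{HK}(\beta)$ fails on $\G_\rho$ for every $\beta$, every Ahlfors regular measure and every strongly local regular Dirichlet form. In the second case, $\G_\rho$ is of finite type.
\end{thm}

Thus the estimate of \cite{CQ} can hold for only countably many $\rho$, and the freedom to choose $\mu$ in Theorem \ref{thmA} is necessary.

Theorem \ref{thmA} is an analogue, for diffusions, of the theorem of Vol'berg and Konyagin \cite{VK} on the existence of doubling measures. Its new part is (a)$\Rightarrow$(b); the implication (c)$\Rightarrow$(a) is due to Murugan \cite{Mu20}. Among earlier results, Murugan \cite{Mu25} constructed spaces with prescribed volume growth and walk dimension, whereas here the space is given. On the unit interval, (b) was proved by R.~Anttila and R.~Anttila \cite{AA}, who credit Murugan for the phenomenon. Cao, Qiu and Wang \cite{CQW} constructed a diffusion on the Sierpinski carpet with sub-Gaussian estimates for a non-standard measure.

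The main step is a renormalization that turns a weight with good estimates at one scale into a weight with the same constants at the next larger scale. We concentrate the conductance on thin tubes joining the points of a net. Each tube has a bottleneck that is far from the other tubes, and we tune it to have conductance exactly one. This keeps the constants from growing with the number of scales. One step of the argument uses a device from Eriksson-Bique's proof of the resistance conjecture \cite{EB}.

The paper is arranged as follows. Section 2 contains the geometric preparations. In Sections 3 and 4 we construct weights on approximating cable systems, and in Section 5 we estimate their harmonic functions. The Dirichlet form is obtained in Section 6. Theorems \ref{thmA} and \ref{thmB} are proved in Sections 7 and 8.

We end with the limits of these results. The forms in Theorem \ref{thmA} depend on choices, and we claim neither self-similarity nor uniqueness for them. So the theorem does not contain these parts of \cite{CQ}. We also do not determine all Pisot parameters for which the Hausdorff measure can be used.

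\section{Preliminary}
Balls are closed. We write $S^r=\{x:d(x,S)\leq r\}$ and $\langle t\rangle=\min\{\max\{t,0\},1\}$. A space is \emph{doubling} if there are $N,D$ such that every $s$-separated subset of a ball of radius $r\geq s$ has at most $N(r/s)^D$ points. The infimum of such $D$ is the \emph{Assouad dimension}. A space is \emph{quasiconvex} if any two points are joined by a path whose length is at most a fixed multiple of their distance.

\begin{lemma}\label{gasket}
Every overlapping Sierpinski gasket $K$ is quasiconvex.
\end{lemma}
\begin{proof}
Each side of $\Delta$ is the union of its images under two of the maps, so $\partial\Delta\subset K$. Let $K_0=\Delta$ and $K_{n+1}=\bigcup_iF_iK_n$. We claim that $\Delta\setminus K_n$ is a finite disjoint union of open equilateral triangles of the form $\{x_0<b_0,\,x_1<b_1,\,x_2<b_2\}$, in barycentric coordinates.

If this holds for $n$, then $\Delta\setminus F_iK_n$ is the disjoint union of $\Delta\cap\{x_i<1-\rho_i\}$ and the images of these triangles. Intersecting over $i$, we write $\Delta\setminus K_{n+1}$ as a disjoint union of nonempty sets $\Delta\cap T$, with $T$ of the stated form. As $T$ is connected and misses $\partial\Delta$, it lies in $\Delta$. This proves the claim.

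Given $x,y\in K$, replace each part of the segment $[x,y]$ inside such a triangle by the shorter arc of its boundary. This gives a path in $K_n$ of length at most $2|x-y|$. Now let $n\to\infty$ and use the Arzel\`a--Ascoli theorem.
\end{proof}

The length metric of a compact quasiconvex space is geodesic and bi-Lipschitz to $d$. The conclusions of Theorem \ref{thmA} are invariant under such a change. So in constructing the form, we assume that $X$ is compact, doubling, geodesic and of diameter $1$.

We use the following criterion. Here $\Gamma(f)$ is the energy measure of $f$, and $f_B$ is the $\mu$-average of $f$ on $B$.

\begin{proposition}\label{criterion}
Let $\mu$ be a doubling measure on $X$, and let $(\mcE,\mcF)$ be a strongly local regular Dirichlet form on $L^2(X,\mu)$. Then $\mathrm{HK}(\beta)$ holds if and only if there is $C>1$ with the following property. For each ball $B$ of radius $r\leq1$, there is $\psi\in\mcF$ with $0\leq\psi\leq1$, $\psi=1$ on $B$ and $\psi=0$ outside $CB$, such that for all quasi-continuous $f\in\mcF$,
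\begin{align}
\int_B(f-f_B)^2d\mu&\leq Cr^\beta\,\Gamma(f)(CB),\label{PI}\\
\int f^2d\Gamma(\psi)&\leq C\,\Gamma(f)(CB)+Cr^{-\beta}\int_{CB}f^2d\mu.\label{CS}
\end{align}
\end{proposition}

This is due to Barlow, Bass and Kumagai \cite{BBK} and Grigor'yan, Hu and Lau \cite{GHL15}. See \cite[Theorem 4.5]{KM23} for a version that includes bounded spaces, and \cite[Lemma 6.2]{Mu24} for the form \eqref{CS} of the cutoff Sobolev inequality. On a geodesic space, the full lower bound follows from the near-diagonal one by chaining \cite{GT}.

The next lemma provides the tubes. Randomly shifted Voronoi cells, used in its proof, also appear in graph algorithms \cite{MPX}. Let $V$ be a maximal $1$-separated set in a compact geodesic space with doubling constants $N,D$. Given $a_u\in[0,1/4]$ for $u\in V$, put
\[g_u=d(\cdot,u)+a_u,\qquad g=\min_{u\in V}g_u.\]
Then $g\leq5/4$, and $g_v(u)-g_u(u)\geq3/4$ for $v\neq u$.

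\begin{lemma}\label{tubes}
There is $\delta\in(0,1/10)$, depending only on $N,D$, for which we can choose the $a_u$ and a graph $(V,E)$ with the following properties.

(a). If $u,v\in V$ and $d(u,v)\leq3$, then $u$ and $v$ are joined by a path in $(V,E)$ with all vertices in $B(u,5)$.

(b). For each $e=\{u,v\}\in E$ there is a set $\gamma_e=[u,z_e]\cup[z_e,v]$, the union of two geodesics of length at most $5/4$, on which $g_y\geq g+\delta$ for all $y\in V\setminus e$. The function $g_v-g_u$ vanishes at $z_e$ and is nonincreasing as we run along $\gamma_e$ from $u$ to $v$.
\end{lemma}
\begin{proof}
For each pair with $d(u,v)\leq3$, fix a geodesic $\sigma_{uv}$ and a $\delta$-dense subset of it with at most $4/\delta$ points. Let the $a_u$ be independent and uniform. Call the pair \emph{bad} if, at one of these points, the functions $g_y$ of three distinct $y\in V\cap B(u,5)$ are within $3\delta$ of each other. This has probability at most $C\delta^{-1}\delta^2$, and it depends only on the $a_y$ with $y\in B(u,5)$. By the Lov\'asz local lemma \cite{AS}, for small $\delta$ we can choose the $a_u$ so that no pair is bad. Then at each point of each $\sigma_{uv}$, at most two vertices $y$ satisfy $g_y\leq g+\delta$.

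Let $\{u,v\}\in E$ if there is a point $z_e$ at which $g_u=g_v=g$ and $g_y>g+\delta$ for all other $y$. The closed sets $\{g_y=g\}$ cover the connected set $\sigma_{uv}$, and two of them that meet on $\sigma_{uv}$ form an edge. This gives (a). As we move from $z_e$ to $u$ along a geodesic, $g_u$ decreases at unit speed, so every $g_y-g_u$ is nondecreasing. The same holds for $v$, and (b) follows.
\end{proof}

\section{Weights on a cable system}
Fix $\beta>2$. Let $\eps\in(0,1/100)$, to be chosen later, and put $r_k=\eps^k$. Choose maximal $r_k$-separated sets $V_0\subset V_1\subset\cdots$ in $X$, with $\#V_0\geq2$.

For $m\geq1$, let $Y=Y_m$ be the metric graph with vertex set $V_m$ and a cable of length $1$ between any two vertices at distance at most $3r_m$. It is connected. Let $\pi:Y\to X$ fix the vertices and map each cable at constant speed onto a geodesic.

We identify sets in $X$ and functions on $X$ with their pull-backs by $\pi$, except that $V_k$ always denotes a set of vertices of $Y$. Integrals with no indicated measure are with respect to length on $Y$. For a positive continuous function $w$ on $X$ and $f\in H^1(Y)$, put
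\[Q_w(f;U)=\int_Uw|f'|^2,\qquad Q_w(f)=Q_w(f;X).\]

\begin{definition}
Let $A\geq2$ and $0\leq k\leq m$. The weight $w$ is \emph{balanced at level $k$} if the following hold for all $u\in V_k$ and $f\in H^1(Y)$.

(B1). $|f(u)-f(v)|^2\leq AQ_w(f;B(u,9r_k))$ for $v\in V_k\cap B(u,3r_k)$.

(B2). There is $\psi_u\in H^1(Y)$, independent of $f$, with $0\leq\psi_u\leq1$, $\psi_u=1$ on $B(u,r_k)$ and $\psi_u=0$ outside $B(u,5r_k)$, such that
\[Q_w(\psi_u)\leq A,\qquad \int w\,(f-f(u))^2|\psi_u'|^2\leq\eps^{-3/2}Q_w(f;B(u,30r_k)).\]

(B3). $A^{-1}\leq\eps^{\beta(m-k)}\int_{B(u,r_k)}w\leq A$.
\end{definition}

If $A$ is large and $\eps$ is small in terms of $N,D$, then $w=1$ is balanced at level $m$. Indeed, take $\psi_u=\langle2-d(\cdot,u)/r_m\rangle$. Only boundedly many cables meet $B(u,2r_m)$, and each is joined to $u$ by boundedly many cables in $B(u,30r_m)$.

For the rest of this section and in the next, $w$ is balanced at level $k+1$. We rescale the metric so that $r_k=1$ and $r_{k+1}=\eps$, and we write $V=V_k$, $Z=V_{k+1}$ and $Q^\chi=Q_{\chi w}$. Constants $C$ depend only on $N,D$, and constants $C_A$ only on $N,D,A$.

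Call $\chi:X\to(0,\infty)$ \emph{tame} if $\log\chi$ is $\eps^{-1}$-Lipschitz. Sums and maxima of tame functions are tame. The basic examples are
\[\chi_S=e^{-d(\cdot,S)/\eps},\qquad S\subset X\text{ compact}.\]
At most $Cj^D/\eps$ points of $Z$ are within distance $j\eps$ of a tube $\gamma_e$, for $j\geq1$. Hence
\begin{equation}\label{count}
\sum_{z\in Z}\chi_{\gamma_e}(z)\leq C/\eps,\qquad\text{and similarly}\qquad\sum_{z\in Z}\chi_{\{u\}}(z)\leq C.
\end{equation}
If $\chi=\max_i\lambda_i\chi_{S_i}$ is a finite maximum, a \emph{source} of $z$ is a point $p\in S_i$ with $\chi(z)=\lambda_ie^{-d(z,p)/\eps}$.

For $\xi:X\to[0,1]$, define
\[\tilde\xi=\sum_{z\in Z}\xi(z)\psi_z\Big/\sum_{z\in Z}\psi_z,\]
using the functions of (B2) at level $k+1$. The denominator is at least $1$, and $\tilde\xi(x)$ is an average of values of $\xi$ on $B(x,5\eps)$.

\begin{lemma}\label{tools}
Let $\chi$ be tame and $f\in H^1(Y)$.

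(a). Let $\sigma$ be a geodesic of length at most $3$ on which $\chi\geq\kappa$. If $z,z'\in Z$ are within $\eps$ of its two ends, then
\[|f(z)-f(z')|^2\leq C_A(\kappa\eps)^{-1}Q^\chi(f;\sigma^{10\eps}).\]

(b). Let $\chi=\max_i\lambda_i\chi_{S_i}$ and $Z_0\subset Z$. For $z\in Z_0$, choose a source $p_z$, a geodesic $\sigma_z$ from $z$ to $p_z$, and $z^*\in Z\cap B(p_z,\eps)$. Then
\[\sum_{z\in Z_0}\chi(z)|f(z)-f(z^*)|^2\leq C_AQ^\chi\Big(f;\bigcup_{z\in Z_0}\sigma_z^{10\eps}\Big).\]

(c). Let $\xi:X\to[0,1]$ be $C$-Lipschitz, and let $U\subset X$ be Borel. Let $Z_0$ consist of those $z\in Z\cap U^{5\eps}$ for which $\xi$ is not constant on $B(z,10\eps)$. Then
\[\int_U\chi wf^2|\tilde\xi'|^2\leq C_A\eps^2\sum_{z\in Z_0}\chi(z)f(z)^2+C\eps^{1/2}Q^\chi(f;U^{35\eps}).\]
\end{lemma}
\begin{proof}
(a). Mark points on $\sigma$ at spacing $\eps$, the last step possibly shorter. Choose $z_i\in Z$ within $\eps$ of them, starting at $z$ and ending at $z'$. Then $d(z_i,z_{i+1})\leq3\eps$, and the balls $B(z_i,9\eps)$ have bounded overlap. Apply (B1) and the Cauchy--Schwarz inequality.

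(b). Take such a chain from $z_0=z$ to $z^*$ along $\sigma_z$. Since $p_z$ is a source, $\chi(z_i)\geq e^{i-2}\chi(z)$. Therefore
\[\chi(z)|f(z)-f(z^*)|^2\leq C_A\sum_i(1+i)^2e^{-i}Q^\chi(f;B(z_i,9\eps)).\]
For fixed $i$, a given point is the $i$-th point of the chain for at most $C(1+i)^D$ values of $z$. Now sum over $z$.

(c). We have $\tilde\xi'=\sum_z(\xi(z)-\tilde\xi)\psi_z'/\sum_z\psi_z$. Hence $|\tilde\xi'|^2\leq C\eps^2\sum_{z\in Z_0}|\psi_z'|^2$ a.e. on $U$. Use $f^2\leq2f(z)^2+2(f-f(z))^2$ and (B2).
\end{proof}

\section{A renormalization step}
\begin{theorem}\label{renorm}
There are $A,\eps,C_*$, depending only on $N,D,\beta$, for which $w=1$ is balanced at level $m$ and the following holds. If $w$ is balanced at level $k+1$, then $Ww$ is balanced at level $k$ for some $W:X\to[C_*^{-1},C_*]$ such that $\log W$ is $r_{k+1}^{-1}$-Lipschitz and $W\geq2$ on $V_k$. If $D<2$, then $W\geq2$ on $X$.
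\end{theorem}

We will choose $A$ first, then an integer $J$, and then $\eps$. We always assume that $\eps$ is small in terms of $N,D,\beta,A,J$. We write $o(1)$ for quantities that tend to $0$ with $\eps$ when these are fixed.

Take the graph $(V,E)$ of Lemma \ref{tubes}, and put $\eta=\delta/100$. Let $b=2$ if $D<2$, and $b=0$ otherwise. In both cases
\begin{equation}\label{floor}
\eps^2b\,\#(Z\cap B(u,30))=o(1)\qquad\text{for }u\in V.
\end{equation}

\subsection{Tuning one tube}
Fix $e=\{u,v\}\in E$. Put
\[G_e=g_v-g_u,\qquad \gamma_e^\circ=\gamma_e\cap\{|G_e|\geq\eta\},\qquad B_e=\{d(\cdot,\gamma_e)\leq1\}.\]
The function $G_e$ is $2$-Lipschitz, and $B_e\subset B(u,4)\cap B(v,4)$. For $t>0$ and $1\leq\Lambda\leq2^J$, define
\begin{gather*}
\chi_{t,\Lambda}=t\max\{\chi_{\gamma_e},\Lambda\chi_{\gamma_e^\circ}\},\\
c(t,\Lambda)=\inf\{Q^{\chi_{t,\Lambda}+b}(f;B_e):f(u)=1,\ f(v)=0\}.
\end{gather*}
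Thus $\Lambda$ raises the conductance of the whole tube except its middle part.

\begin{lemma}\label{tune}
There are $t\in[(C_A\eps)^{-1},C_A/\eps]$, $\Lambda\in[2,2^J]$ and $h_e\in H^1(Y)$, with $0\leq h_e\leq1$, $h_e(u)=1$ and $h_e(v)=0$, such that $W_e=\chi_{t,\Lambda}$ satisfies
\begin{gather}
|f(u)-f(v)|^2\leq Q^{W_e+b}(f;B_e)\quad\text{for all }f,\qquad Q^{W_e+b}(h_e;B_e)\leq2,\label{unit}\\
\eps^2\sum_{z\in Z_e^+}W_e(z)|h_e(z)-1|^2+\eps^2\sum_{z\in Z_e^-}W_e(z)|h_e(z)|^2\leq C_A/J.\label{flat}
\end{gather}
Here $Z_e^\pm=\{z\in Z:d(z,\gamma_e)\leq\eta/4,\ \pm G_e(z)\geq3\eta\}$.
\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{cond}
t\eps/C_A\leq c(t,\Lambda)\leq C_At\eps+o(1).
\end{equation}
The lower bound is Lemma \ref{tools}(a), applied to the two halves of $\gamma_e$. For the upper bound, use the test function $\tilde\xi$, where $\xi=\langle1/2+2G_e/\eta\rangle$. The points of $Z_0$ in Lemma \ref{tools}(c) satisfy $|G_e|\leq\eta/2$, so there $\Lambda\chi_{\gamma_e^\circ}\leq2^Je^{-\eta/(4\eps)}$. The bound now follows from \eqref{count} and \eqref{floor}.

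The function $c$ is nondecreasing in both variables, and $c(\lambda t,\Lambda)\leq\lambda c(t,\Lambda)$ for $\lambda\geq1$. So it is continuous in $t$. For $0\leq j\leq J$, let $t_j$ be the least solution of $c(t_j,2^j)=1$. These numbers are nonincreasing, and $C_A^{-1}\leq\eps t_j\leq C_A$ by \eqref{cond}. Hence $t_{j-1}\leq(1+C_A/J)t_j$ for some $j\geq1$. Take $t=t_j$ and $\Lambda=2^j$. Then
\[c(t,\Lambda)=1,\qquad c(t,\Lambda/2)\geq t_j/t_{j-1}\geq1-C_A/J.\]
Choose $h_e$, with values in $[0,1]$ and the required values at $u,v$, so that $Q^{W_e+b}(h_e;B_e)\leq1+1/J$. This gives \eqref{unit}.

Let $U_e=\{x\in B_e:|G_e(x)|\geq\eta+2d(x,\gamma_e)\}$. For $x\in U_e$, every nearest point of $\gamma_e$ lies in $\gamma_e^\circ$. So $W_e=t\Lambda\chi_{\gamma_e}=2\chi_{t,\Lambda/2}$ on $U_e$, and
\begin{equation}\label{core}
\tfrac12Q^{W_e}(h_e;U_e)\leq Q^{W_e+b}(h_e;B_e)-c(t,\Lambda/2)\leq C_A/J.
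\end{equation}

For $z\in Z_e^+$, a nearest point $p_z\in\gamma_e$ is a source for $W_e$, and $G_e(p_z)\geq5\eta/2$. By Lemma \ref{tubes}(b), $p_z\in[u,z_e]$ and $G_e\geq5\eta/2$ on $[u,p_z]$. Hence the $10\eps$-neighbourhoods of $[z,p_z]$ and $[p_z,u]$ lie in $U_e$. Parts (b) and (a) of Lemma \ref{tools} give
\begin{gather*}
\sum_{z\in Z_e^+}W_e(z)|h_e(z)-h_e(z^*)|^2\leq C_AQ^{W_e}(h_e;U_e),\\
|h_e(z^*)-1|^2\leq C_A(t\Lambda\eps)^{-1}Q^{W_e}(h_e;U_e).
\end{gather*}
Since $\sum_zW_e(z)\leq Ct\Lambda/\eps$, the first sum in \eqref{flat} is bounded by \eqref{core}. The second is symmetric.
\end{proof}

\subsection{The new weight}
For $u\in V$, define $s_u$ by
\[s_u\,\eps^{\beta(m-k)}\int\chi_{\{u\}}w=1.\]
By (B3) and \eqref{count}, $C_A^{-1}\leq\eps^\beta s_u\leq C_A$. Put
\[W^\circ=\max\Big\{\max_{e\in E}W_e,\ \max_{u\in V}s_u\chi_{\{u\}}\Big\},\qquad W=W^\circ+b.\]
Then $W$ is tame, $e^{-1/\eps}\leq W^\circ\leq W\leq C_A\eps^{-\beta}$, and $W\geq2$ on $V$. These bounds also show that every point is within distance $2$ of its sources for $W^\circ$. So only boundedly many terms of the maximum matter on a ball of radius $30$.

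Since $W\geq W_e+b$, Lemma \ref{tubes}(a) and \eqref{unit} give (B1) for $Ww$ at level $k$, with a constant $C$ in place of $A$.

For (B3), note that for tame $\chi$,
\[\eps^{\beta(m-k)}\int_U\chi w\leq C_A\eps^\beta\sum_{z\in Z\cap U^\eps}\chi(z).\]
Thus the term $s_u\chi_{\{u\}}$ has mass $1-o(1)$ in $B(u,1)$. Each other vertex contributes at most $1$. The tubes and the constant $b$ contribute at most $C_A2^J\eps^{\beta-2}+o(1)=o(1)$; here we use $\beta>2$. Therefore
\begin{equation}\label{mass}
\tfrac12\leq\eps^{\beta(m-k)}\int_{B(u,1)}Ww\leq C.
\end{equation}

\subsection{The cutoff functions}
Fix $u_0\in V$. For $\ell\in\{1,6\}$, let $S=V\cap B(u_0,\ell+2)$, and put
\[G=\min_{v\in V\setminus S}g_v-\min_{u\in S}g_u,\qquad \xi_\ell=\Big\langle\frac12+\frac G{2\eta}\Big\rangle,\qquad\Sigma_\ell=\{|G|\leq6\eta\}.\]
If $S=V$, take $G=1$. We have $G\geq3/4$ on $B(u_0,\ell)$, $G\leq-3/4$ outside $B(u_0,\ell+4)$, and $|G|\geq3/4$ on $V$. Hence $\tilde\xi_\ell=1$ on $B(u_0,\ell)$ and $\tilde\xi_\ell=0$ outside $B(u_0,\ell+4)$. Also, $\Sigma_\ell$ lies in $B(u_0,\ell+4)\setminus B(u_0,\ell)$ and has distance at least $1/4$ from $V$.

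\begin{lemma}\label{glue}
There is $F\in H^1(Y)$ with $F=1$ on $B(u_0,1)$, $F=0$ outside $B(u_0,5)$, and $Q^W(F)\leq C+C_A/J+o(1)$.
\end{lemma}
\begin{proof}
Take $\ell=1$ and omit the index. Suppose that $x\in\Sigma$ and $d(x,\gamma_e)\leq10\eta$. For $y\notin e$, Lemma \ref{tubes}(b) gives $g_y(x)\geq g(x)+\delta-20\eta>g(x)+6\eta$. So $e=\{u,v\}$, where $u\in S$ and $v\notin S$ attain the two minima in $G(x)$. In particular $e$ is unique, and $G(x)=G_e(x)$ when $e$ is oriented in this way. It follows that
\begin{equation}\label{near}
W=W_e+b\quad\text{on }\Sigma\cap\gamma_e^\eta.
\end{equation}
Call a point of $\Sigma$ \emph{far} if its distance from every tube is at least $\eta/10$. At such points $W^\circ\leq C_A\eps^{-\beta}e^{-\eta/(10\eps)}$. With \eqref{floor}, this gives
\begin{equation}\label{far}
\eps^2\sum_{z\in Z\text{ far}}W(z)=o(1).
\end{equation}

For each of the boundedly many edges $e$ from $S$ to $V\setminus S$, put
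\[\zeta_e=\langle5-|G|/\eta\rangle\,\langle3-4d(\cdot,\gamma_e)/\eta\rangle.\]
The functions $\tilde\zeta_e$ are supported in the disjoint sets $\Sigma\cap\gamma_e^\eta$. Orient $h_e$ to equal $1$ at the end of $e$ in $S$, and let
\[F=\tilde\xi+\sum_e\tilde\zeta_e(h_e-\tilde\xi).\]
Then $F$ has the required values, and
\[F'=\Big(1-\sum_e\tilde\zeta_e\Big)\tilde\xi'+\sum_e\tilde\zeta_eh_e'+\sum_e(h_e-\tilde\xi)\tilde\zeta_e'.\]
We estimate the integral of the square of each term against $Ww$.

The first term vanishes unless $|G|\leq2\eta$ and all tubes are at distance at least $\eta/3$. It contributes $o(1)$, by Lemma \ref{tools}(c) with $f=1$ and \eqref{far}.

The second term contributes at most $C$, by \eqref{near} and \eqref{unit}.

For the third term, fix $e$. The part where $d(\cdot,\gamma_e)\geq\eta/5$ contributes $o(1)$, again by \eqref{far}, since $|h_e-\tilde\xi|\leq1$. On the remaining part, $\tilde\zeta_e'$ vanishes unless $7\eta/2\leq|G|\leq11\eta/2$. Where $G>0$ on this set, we have $\tilde\xi=1$, and we apply Lemma \ref{tools}(c) with $f=h_e-1$. The points of $Z_0$ lie in $Z_e^+$. By \eqref{near}, \eqref{flat}, \eqref{floor} and \eqref{unit}, the contribution is at most $C_A/J+o(1)$. Where $G<0$, use $f=h_e$ and $Z_e^-$ instead.
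\end{proof}

Let $\psi$ minimize $Q^W$ among the functions equal to $1$ on $B(u_0,1)$ and to $0$ outside $B(u_0,5)$. Then $0\leq\psi\leq1$ and $Q^W(\psi)\leq Q^W(F)$. The splitting of $f$ in the next proof comes from \cite{EB}, where it is credited in part to Anttila and Murugan.

\begin{lemma}\label{split}
If $f(u_0)=0$, then $\int Wwf^2|\psi'|^2\leq\eps^{-3/2}Q^W(f;B(u_0,30))$.
\end{lemma}
\begin{proof}
Write $q=Q^W(f;B(u_0,30))$. Put $f_1=\tilde\xi_1f$ and $f_2=(\tilde\xi_6-\tilde\xi_1)f$, so that $f=f_1+f_2$ on $B(u_0,5)$. Both $f_1^2(1-\psi)$ and $f_2^2\psi$ vanish on $B(u_0,1)$ and outside $B(u_0,5)$. Using them as test functions in the equation for $\psi$, we get
\[\int Wwf_i^2|\psi'|^2\leq2\int Ww|f_if_i'\psi'|,\qquad\text{hence}\qquad\int Wwf_i^2|\psi'|^2\leq4Q^W(f_i).\]
By the product rule and Lemma \ref{tools}(c), with $Z_1=Z\cap(\Sigma_1\cup\Sigma_6)\subset B(u_0,10)$,
\[\int Wwf^2|\psi'|^2\leq Cq+C_A\eps^2\sum_{z\in Z_1}\big(W^\circ(z)+b\big)f(z)^2.\]

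We have already proved (B1) for $Ww$. Chaining it gives $f(v)^2\leq Cq$ for $v\in V\cap B(u_0,15)$. A source $p_z$ of $z\in Z_1$ for $W^\circ$ lies in $B(u_0,12)$. It is either a vertex, in which case we take $z^*=p_z$, or a point of a tube, along which $W\geq(C_A\eps)^{-1}$. So $f(z^*)^2\leq C_Aq$ by Lemma \ref{tools}(a). Since $Z_1$ has distance at least $1/4$ from $V$, \eqref{count} gives $\sum_{Z_1}W^\circ(z)\leq C_A2^J\eps^{-2}$. Together with Lemma \ref{tools}(b), this yields
\[\eps^2\sum_{z\in Z_1}W^\circ(z)f(z)^2\leq C_A2^Jq.\]

If $b=2$, apply Lemma \ref{tools}(a) along a geodesic from $z$ to $V$ to get $f(z)^2\leq C_Aq/\eps$. By \eqref{floor}, the terms with $b$ contribute at most $q/\eps$. The total is at most $\eps^{-3/2}q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{renorm}]
The constants $C$ in (B1) for $Ww$, in \eqref{mass} and in Lemma \ref{glue} depend only on $N,D$. Choose $A$ to exceed each of them by $1$, and large enough for level $m$. Then choose $J$ so that $C_A/J\leq1/2$ in Lemma \ref{glue}. Finally, choose $\eps$ small.
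\end{proof}

\section{Harmonic functions on the cable system}
We return to the original metric. From now on, constants depend only on $N,D,\beta$, and never on $m$.

Starting from the weight $1$ at level $m$, Theorem \ref{renorm} produces functions $W_{m-1},\dots,W_0$ such that $W_k\cdots W_{m-1}$ is balanced at level $k$. Put
\[w=W_0\cdots W_{m-1},\qquad c_k=W_0\cdots W_{k-1},\qquad c_0=1,\qquad Q=Q_w.\]
Then $\log c_k$ is $2r_k^{-1}$-Lipschitz and $c_{k+1}\asymp c_k$. Passing to a level $j\leq k$ with $r_j\asymp r_k+d(x,y)$, we find $p$ such that
\begin{equation}\label{slow}
c_k(x)\leq C(1+d(x,y)/r_k)^pc_k(y).
\end{equation}
Moreover,
\begin{equation}\label{grow}
c_j(u)\geq2^{j-k}c_k(u)\quad\text{for }j\geq k\text{ and }u\in V_k,\text{ and for all }u\in X\text{ if }D<2.
\end{equation}
Let $k<m$, $u\in V_k$ and $v\in V_{k+1}\cap B(u,3r_k)$. Lemma \ref{tools}(a) and (B2) give
\begin{gather}
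c_k(u)|f(u)-f(v)|^2\leq CQ(f;B(u,4r_k)),\label{res}\\
Q(\psi_u^k)\leq Cc_k(u),\qquad\int w(f-f(u))^2|(\psi_u^k)'|^2\leq CQ(f;B(u,30r_k)),\label{cut}
\end{gather}
where $\psi_u^k$ is the cutoff function at level $k$. By (B3) at levels $k$ and $k+1$, the measure $\mu_m=r_m^\beta\pi_*(w\,dx)$ satisfies
\begin{equation}\label{vol}
\mu_m(B(x,r_k))\asymp r_k^\beta c_k(x),\qquad x\in X.
\end{equation}

For $S\subset X$, let $\varphi_S^k=\max\{\psi_u^k:u\in V_k\cap S^{r_k}\}$. It equals $1$ on $S$ and $0$ outside $S^{6r_k}$. After increasing $p$, we have $Q(\varphi^k_{B(x,Mr_k)})\leq CM^pc_k(x)$ for $M\geq1$.

Let $P$ be a set of vertices. We say that $h$ is \emph{harmonic in $U$ off $P$} if $\int wh'\varphi'=0$ whenever $\varphi$ vanishes on $P$ and outside $U$. Suppose that $f=h-a$ or $f=(h-a)_+$ vanishes on $P\cap U$, and that $\varphi=0$ outside $U$. The test function $\varphi^2f$ then gives the Caccioppoli inequality
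\begin{equation}\label{cacc}
\int w\varphi^2|f'|^2\leq4\int wf^2|\varphi'|^2.
\end{equation}

\begin{lemma}\label{decay}
Let $h$ be harmonic in $S^r$ off $V_k$. If $f=h-a$ or $f=(h-a)_+$ vanishes on $V_k\cap S^r$, then $Q(f;S)\leq Ce^{-cr/r_k}Q(f;S^r)$.
\end{lemma}
\begin{proof}
We use the hole-filling argument. Let $40r_k\leq s\leq r-40r_k$, and take $\varphi=\varphi^k_{S^s}$ in \eqref{cacc}. Only the $\psi_u^k$ with $s-5r_k\leq d(u,S)\leq s+r_k$ contribute to $\varphi'$, and $f(u)=0$ for these $u$. By \eqref{cut},
\[Q(f;S^{s-40r_k})\leq C\big(Q(f;S^{s+40r_k})-Q(f;S^{s-40r_k})\big).\]
Thus $Q(f;S^{s-40r_k})\leq\frac C{C+1}Q(f;S^{s+40r_k})$, and we iterate.
\end{proof}

\begin{lemma}\label{maxp}
There is a function $\Theta$, with $\Theta(M)\to0$ as $M\to\infty$, for which the following holds. Let $x\in Y$, and let $h$ be harmonic in $B=B(x,Mr_k)$ off $V_k$. If $h\leq1$ on $B$ and $h\leq0$ on $V_k\cap B$, then $h(x)\leq\Theta(M)$.
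\end{lemma}
\begin{proof}
We may assume $M\geq100$. For $k\leq j\leq m$, put
\[s_j=2^{k-j}Mr_k,\qquad M_j=s_j/r_j\geq50^{j-k}M,\qquad a_j=\max_{V_j\cap B(x,s_j)}h_+.\]
Then $a_k=0$. Let $j<m$ and $v\in V_{j+1}\cap B(x,s_{j+1})$, and choose $u\in V_j\cap B(v,r_j)$. On $B(u,s_j/3)\subset B(x,s_j)$, the function $f=(h-a_j)_+$ is at most $1$ and vanishes on $V_j$. By \eqref{cacc},
\[Q(f;B(u,s_j/4))\leq CM_j^pc_j(u).\]
Lemma \ref{decay} and \eqref{res} now give $f(v)^2\leq CM_j^pe^{-cM_j}$. Hence
\[a_m\leq\sum_{j=k}^{m-1}\big(CM_j^pe^{-cM_j}\big)^{1/2},\]
which tends to $0$ as $M\to\infty$, uniformly in $k$ and $m$. Finally, $h$ is monotone on the cable containing $x$, so $h(x)\leq a_m$.
\end{proof}

Fix $M\geq100$ with $\Theta(M)\leq1/4$.

\begin{lemma}\label{oscl}
There is $\lambda<1$ such that, if $k<m$, $v\in V_k$ and $h$ is harmonic in $B(v,3Mr_k)$ off $\{v\}$, then
\[\osc_{B(v,2r_k)}h\leq\lambda\osc_{B(v,3Mr_k)}h.\]
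\end{lemma}
\begin{proof}
We may assume that $0\leq h\leq1$ on the larger ball and $h(v)\geq1/2$. We use Moser's logarithmic estimate. For $s>0$, put $f=\min\{h_+,1/2\}+s$, and let $\varphi=\varphi^k_{B(v,2Mr_k)}$. The test function $\varphi^2\big(1/f-1/(1/2+s)\big)$ vanishes wherever $h\geq1/2$, in particular at $v$. It gives
\[\int w\varphi^2|(\log f)'|^2\leq4Q(\varphi)\leq Cc_k(v).\]
Chaining \eqref{res}, we get $|\log f(u)-\log f(v)|\leq C$ for $u\in V_k\cap B(v,(M+2)r_k)$. Letting $s\to0$ shows that $h\geq a$ at these points, for a constant $a>0$. Lemma \ref{maxp}, applied to $1-h/a$, gives $h\geq a/2$ on $B(v,2r_k)$.
\end{proof}

For a function $f$ on $V_k$, let $H_kf$ be its extension to $Y$ of least energy $Q$. It is harmonic off $V_k$, and its values lie between $\min f$ and $\max f$.

\begin{proposition}\label{holder}
There is $\tau>0$ such that, for $|f|\leq1$, $x\in X$ and $k<j\leq m$,
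\[\osc_{B(x,r_j)}H_kf\leq C(r_j/r_k)^{\tau},\qquad Q(H_kf;B(x,r_j))\leq C(r_j/r_k)^{2\tau}c_j(x).\]
\end{proposition}
\begin{proof}
Write $h=H_kf$, and fix $l$ with $\eps^{-l}\geq4M$. Let $k+2l\leq j<m$, and choose $v\in V_j\cap B(x,r_j)$. If $B(v,3Mr_j)$ misses $V_k$, apply Lemma \ref{oscl} at $v$ and level $j$. Otherwise it contains some $v'\in V_k$. Then $B(x,r_j)\subset B(v',2r_{j-l})$, and $B(v',3Mr_{j-l})$ contains no other point of $V_k$. So we can apply the lemma at $v'$ and level $j-l$. In both cases
\[\osc_{B(x,r_j)}h\leq\lambda\osc_{B(x,r_{j-2l})}h,\]
and the first estimate follows by iteration.

The ball $B(x,7r_j)$ contains at most one point of $V_k$. Let $a$ be the value of $h$ at that point, or any value of $h$ on the ball if there is no such point. The second estimate follows from \eqref{cacc} for $h-a$, with $\varphi=\varphi^j_{B(x,r_j)}$.
\end{proof}

\section{Construction of the Dirichlet form on $X$}
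We now indicate the dependence on $m$. For $f$ on $V_k$, let $T_k^{(m)}(f)=Q(H_k^{(m)}f)$. This is a Markovian quadratic form. The extension $\sum_{u\in V_k}f(u)\psi_u^{k+1}$ shows that it is bounded uniformly in $m$, for fixed $k$.

By \eqref{vol}, Proposition \ref{holder} and a diagonal argument, there is a subsequence of $m$ along which, for all $k$ and $f$,
\begin{gather*}
c_k^{(m)}\to c_k\text{ uniformly},\qquad\mu_m\to\mu\text{ weakly},\qquad T_k^{(m)}\to T_k,\\
\sup_{Y_m}\big|H_k^{(m)}f-(H_kf)\circ\pi\big|\to0,\quad\text{where }H_kf\in C(X).
\end{gather*}
The estimates \eqref{slow}, \eqref{grow} and \eqref{vol} pass to the limit. In particular, $\mu$ is doubling. For $l\geq k$ we have $T_k(f)\leq T_l(f)$ and $T_l(H_kf)=T_k(f)$. As in Kigami's theory of compatible sequences \cite{Ki1}, we pass to the increasing limit.

\begin{definition}
For $f\in C(X)$, let $\mcE(f)=\lim_kT_k(f|_{V_k})$. Let $\mcC=\{f\in C(X):\mcE(f)<\infty\}$.
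\end{definition}

The space $\mcC$ is an algebra containing the constants and all $H_kf$, and normal contractions operate on $(\mcE,\mcC)$. By Lemma \ref{maxp}, for $f\in C(X)$ and $r>0$,
\begin{equation}\label{approx}
\sup_{Y_m}\big|H_k^{(m)}f-f\circ\pi\big|\leq\sup_{d(x,y)\leq r}|f(x)-f(y)|+\Theta(r/r_k)\osc_Xf.
\end{equation}
So $H_kf\to f$ uniformly, and $\mcC$ is dense in $C(X)$.

We next identify the energy measures. Let $f,\varphi\in\mcC$, and put $F=H_l^{(m)}f$ and $\Phi=H_l^{(m)}\varphi$. Both are harmonic off $V_l$, so
\[\int w\Phi|F'|^2=Q(F,F\Phi)-\tfrac12Q(F^2,\Phi)=T_l^{(m)}(f,f\varphi)-\tfrac12T_l^{(m)}(f^2,\varphi).\]
By \eqref{approx} and the density of $\mcC$, the measures $\pi_*(w|F'|^2dx)$ converge weakly, as $m\to\infty$ and then $l\to\infty$, to a measure $\Gamma(f)$ of mass $\mcE(f)$. It satisfies
\begin{equation}\label{emeas}
\int\varphi\,d\Gamma(f)=\mcE(f,f\varphi)-\tfrac12\mcE(f^2,\varphi),\qquad\varphi\in\mcC.
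\end{equation}
Hence \eqref{res} gives, for $u\in V_k$ and $v\in V_{k+1}\cap B(u,3r_k)$,
\begin{equation}\label{res2}
c_k(u)|f(u)-f(v)|^2\leq C\,\Gamma(f)(B(u,4r_k)).
\end{equation}
Now let $h=H_kf$ with $|f|\leq1$. For $l\geq k$, the energy of $H_l^{(m)}h-H_k^{(m)}f$ tends to $0$ as $m\to\infty$, since this function is harmonic off $V_l$ and tends to $0$ on $V_l$. So Proposition \ref{holder} and a covering argument give
\begin{equation}\label{morrey}
\Gamma(h)(B(x,r_j))\leq C(r_j/r_k)^{2\tau}c_j(x),\qquad j\geq k.
\end{equation}

The following telescoping argument is standard. Anttila \cite{An} used bounds like \eqref{morrey} in this way to obtain cutoff Sobolev inequalities.

\begin{lemma}\label{trace}
Let $a>0$, and let $\nu$ be a measure with $\nu(B(y,r_j))\leq\kappa(r_j/r_k)^{a}c_j(y)$ for all $y\in X$ and $j\geq k$. Then, for $f\in\mcC$ and $u\in V_k$,
\[\int_{B(u,2r_k)}|f-f(u)|^2d\nu\leq C(a)\,\kappa\,\Gamma(f)(B(u,10r_k)).\]
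\end{lemma}
\begin{proof}
On $B=B(u,2r_k)$, put $p_k(x)=u$. For $j>k$, let $p_j(x)$ be a Borel choice of a nearest point of $V_j$. Then $f\circ p_j\to f$ uniformly. By \eqref{res2},
\begin{align*}
\int_B|f\circ p_{j+1}-f\circ p_j|^2d\nu&\leq C\sum_{y\in p_j(B)}\frac{\nu(B(y,2r_j))}{c_j(y)}\,\Gamma(f)(B(y,4r_j))\\
&\leq C\kappa(r_j/r_k)^a\,\Gamma(f)(B(u,10r_k)).
\end{align*}
Take square roots and sum over $j\geq k$.
\end{proof}

For $\nu=\mu$ we may take $a=\beta$ and $\kappa=Cr_k^\beta$. This gives
\begin{gather}
\int_{B(u,2r_k)}|f-f(u)|^2d\mu\leq Cr_k^\beta\,\Gamma(f)(B(u,10r_k)),\label{PI2}\\
c_k(u)f(u)^2\leq C\,\Gamma(f)(B(u,10r_k))+Cr_k^{-\beta}\int_{B(u,2r_k)}f^2d\mu.\label{point}
\end{gather}

\begin{theorem}
The form $(\mcE,\mcC)$ is closable in $L^2(X,\mu)$. Its closure $(\mcE,\mcF)$ is a strongly local regular Dirichlet form, and $\Gamma(f)$ is the energy measure of $f\in\mcC$.
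\end{theorem}
\begin{proof}
Let $f_n\in\mcC$ be $\mcE$-Cauchy and tend to $0$ in $L^2$. For $u\in\bigcup_kV_k$ and large $k$, \eqref{point} gives $\limsup_nf_n(u)^2\leq C\sup_n\mcE(f_n)/c_k(u)$. By \eqref{grow}, $f_n(u)\to0$. Therefore
\[T_k(f_n)=\lim_{l}T_k(f_n-f_l)\leq\limsup_l\mcE(f_n-f_l)\]
for every $k$, and so $\mcE(f_n)\to0$. Thus the form is closable. Its closure is Markovian \cite[Theorem 3.1.1]{FOT} and regular, and \eqref{emeas} identifies the energy measures.

Let $f_1,f_2\in\mcC$ have supports at distance greater than $2r$, and put $S=(\supp f_1)^r$. Apply Lemma \ref{decay} to $H_k^{(m)}f_2$ on $S$, and to $H_k^{(m)}f_1$ on $X\setminus S$. By the Cauchy--Schwarz inequality,
\[|T_k(f_1,f_2)|\leq Ce^{-cr/r_k}\big(\mcE(f_1)\mcE(f_2)\big)^{1/2}.\]
So $\mcE(f_1,f_2)=0$. Since $\mcC$ is dense in $C(X)$ and stable under truncation, the jumping measure in the Beurling--Deny formula \cite[Theorem 3.2.1]{FOT} vanishes. The killing measure vanishes because $\mcE(1)=0$.
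\end{proof}

\section{Transition density estimate}
\begin{proof}[Proof of Theorem \ref{thmA}]
Assume (a). We check the conditions of Proposition \ref{criterion}. It is enough to consider $f\in\mcC$, since an $\mcE_1$-convergent sequence has a subsequence converging quasi-everywhere, and energy measures do not charge sets of capacity zero.

The Poincar\'e inequality \eqref{PI} follows from \eqref{PI2}. Given $B=B(x,r)$, let $k$ be least with $Mr_k\leq r/4$. Put
\[h=H_k\mathbf 1_{B(x,3r/2)},\qquad\psi=\langle2h-1/2\rangle.\]
By Lemma \ref{maxp}, $h\geq3/4$ on $B$ and $h\leq1/4$ outside $B(x,7r/4)$. So $\psi=1$ on $B$, and $\psi$ and $\Gamma(\psi)$ are supported in $2B$. Also $\Gamma(\psi)\leq4\Gamma(h)$. By \eqref{morrey} and Lemma \ref{trace}, for $u\in V_k$,
\[\int_{B(u,2r_k)}f^2d\Gamma(\psi)\leq C\,\Gamma(f)(B(u,10r_k))+Cc_k(u)f(u)^2.\]
Apply \eqref{point}, and sum over the boundedly many $u\in V_k\cap(2B)^{r_k}$. This proves \eqref{CS}, and hence (b).

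Clearly (b) implies (c). Under (c), $X$ is doubling because it carries a doubling measure. It satisfies the chain condition by \cite[Theorem 2.11]{Mu20}. So $d$ is bi-Lipschitz to a geodesic metric \cite[Proposition A.1]{KM20}, and (a) holds. The statement on gaskets follows from Lemma \ref{gasket}.

Finally, suppose that the Assouad dimension is less than $2$, and take $D<2$. Let $r_{k+1}<d(x,y)\leq r_k$. Summing \eqref{res2} along the nearest points of $V_j$ to $x$ and to $y$, and using \eqref{grow}, we get
\[|f(x)-f(y)|\leq C\sum_{j\geq k}\big(\mcE(f)/c_j(x)\big)^{1/2}\leq C\big(\mcE(f)/c_k(x)\big)^{1/2}.\]
Hence $\mcF\subset C(X)$, the space $\mcF$ modulo constants is complete for $\mcE$, and $R(x,y)\leq C/c_k(x)$. With regularity and the Markov property, this shows that $(\mcE,\mcF)$ is a resistance form. The function $\psi$ for the ball $B(x,d(x,y)/3)$ gives $R(x,y)\geq c/c_k(x)$. Now use \eqref{vol}.
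\end{proof}

For the negative results we use the other direction of Proposition \ref{criterion}. Suppose that some form on a compact quasiconvex space satisfies $\mathrm{HK}(\beta)$. Let $Z_s$ be a maximal $s$-separated set, and let $\psi_z$ be the function in \eqref{CS} for $B(z,s)$. For $\xi\in C(X)$, put $\xi_s=\sum_z\xi(z)\psi_z/\sum_z\psi_z$. Then $\xi_s\to\xi$ uniformly as $s\to0$. The chain rule and \eqref{CS} with $f=1$ give
\begin{equation}\label{transfer}
\Gamma(\xi_s)(U)\leq Cs^{-\beta}\sum_{z\in Z_s\cap U^{Cs}}\mu(B(z,s))\big(\osc_{B(z,Cs)}\xi\big)^2.
\end{equation}
If $\mcE(\xi_s)\to0$, then $\xi$ is constant by \eqref{PI}.

\medskip
\noindent\textbf{Remark.} Taking $\xi$ Lipschitz recovers the known fact that $\beta\geq2$. Next, let $X$ be the Vicsek tree with its geodesic metric, and let $I$ be a diagonal. Let $\xi(x)$ be the coordinate of the point of $I$ nearest to $x$. It is Lipschitz, and constant on each ball that misses $I$. If $\beta=2$, then \eqref{transfer} gives $\mcE(\xi_s)\leq C\mu(I^{Cs})$. This tends to $0$, since $I$ is porous in $X$ and $\mu$ is doubling. So $\beta=2$ cannot be included in Theorem \ref{thmA}(b).

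\section{Gaskets without a fractional diffusion}
As in \cite{CQ2}, the obstruction in Theorem \ref{thmB} is that two kinds of resistance scale at different rates. After an affine change of coordinates, $\G=\G_\rho$ is generated by
\[F_0(x)=(1-\rho)x+(0,\rho),\qquad F_1(x)=\rho x,\qquad F_2(x)=\rho x+(1-\rho,0).\]

For a word $u$ in the letters $0$ and $*$, the \emph{row} $u$ consists of the $2^{n(u)}$ triangles obtained by replacing each of its $n(u)$ stars by $1$ or $2$. They have a common size $\rho_u$, and their heights fill a common interval $J_u$. The interval $J_u$ is divided into $J_{u*}$ and $J_{u0}$. Let $P_u$ be the set of abscissae of their lower left corners, which belong to $\G$. Put
\[\omega=1/\rho,\qquad\lambda_u=(1-\rho)\omega\rho_u,\qquad\Omega_k=\Big\{\sum_{j=0}^{k-1}\epsilon_j\omega^j:\epsilon_j\in\{0,1\}\Big\}.\]
Then
\begin{equation}\label{rows}
P_{u0}=P_u,\qquad P_{u*^k}=P_u+\lambda_{u*^k}\Omega_k.
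\end{equation}

\begin{lemma}\label{twobounds}
Suppose that $\mathrm{HK}(\beta)$ holds on $\G$ with $\mu(B(x,r))\asymp r^\alpha$, and put $\theta=\beta-\alpha$.

(a). We have $(1-\rho)^\theta+\rho^\theta/2\leq1$. In particular, $\theta>0$.

(b). Let $0<s\leq r\leq1$ and $x_0\in\mathbb R$. Suppose that $n$ heights, pairwise at least $s$ apart, lie in an interval of length $r$. Suppose that at each of them there is a horizontal chain of points of $\G$, with steps at most $s$, from abscissa at most $x_0$ to abscissa at least $x_0+r$. Then $n\leq C(r/s)^{1-\theta}$.
\end{lemma}
\begin{proof}
(a). Put $\Phi=(1-\rho)^\theta+\rho^\theta/2$, $p_0=(1-\rho)^\theta/\Phi$ and $p_*=\rho^\theta/(2\Phi)$. Let $\xi$ be the continuous increasing function of the height whose increment over $J_u$ is $p_u=\prod_ip_{u_i}$. Let $\mathcal U_s$ be the set of words that are minimal with $\rho_u\leq s$.

By Lemma \ref{gasket}, two points of $B(z,Cs)$ are joined by a path in $\G\cap B(z,C's)$. So $\osc_{B(z,Cs)}\xi$ is at most the sum of $p_u$ over those $u\in\mathcal U_s$ whose row meets $B(z,C's)$. There are boundedly many such $u$, and each triangle of these rows meets boundedly many of these balls. By \eqref{transfer},
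\[\mcE(\xi_s)\leq C\sum_{u\in\mathcal U_s}2^{n(u)}\rho_u^{-\theta}p_u^2=C\sum_{u\in\mathcal U_s}p_u\Phi^{-|u|}.\]
If $\Phi>1$, this tends to $0$, although $\xi$ is not constant.

(b). Since $\theta>0$, summing \eqref{PI} over dyadic balls shows that each $f\in\mcF$ has a continuous version, with
\[|f(x)-f(y)|^2\leq Cd(x,y)^\theta\,\Gamma(f)\big(B(x,Cd(x,y))\big).\]
Thin out each chain so that its abscissae increase within $[x_0-s,x_0+r+s]$, with steps between $s$ and $2s$ except possibly the last. Let $\xi$ be the abscissa divided by $r$, and let $f=\xi_{cr}$ for a small constant $c$. Then $f$ changes by at least $1/2$ along each chain. By \eqref{transfer}, $\Gamma(f)(B)\leq Cr^{-\theta}$ for balls $B$ of radius $Cr$. For each chain $L$, the Cauchy--Schwarz inequality gives
\[\tfrac14\leq C(r/s)s^\theta\,\Gamma(f)(L^{Cs}).\]
The sets $L^{Cs}$ have bounded overlap and lie in a ball of radius $Cr$. Summing over $L$ proves (b).
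\end{proof}

\subsection{The case where $\omega$ is not a Pisot number}
Feng \cite{Fe} proved that if $1<\omega<2$ is not a Pisot number, then the finite sums $\sum_j\epsilon_j\omega^j$, $\epsilon_j\in\{0,\pm1\}$, are dense in $\mathbb R$. We use this to produce long chains, in the manner of \cite{FHOR}.

Multiplying by powers of $\omega$ preserves density. So, given $n\geq2$, we can choose such sums $z_1,\dots,z_n\in[1/n,2/n]$ that involve disjoint sets of exponents. Write $z_i=z_i^+-z_i^-$ according to the signs of the terms. For large $k$, the numbers
\[x_j=\sum_{i\leq j}z_i^++\sum_{i>j}z_i^-,\qquad0\leq j\leq n,\]
belong to $\Omega_k$, and $x_j-x_{j-1}=z_j$.

Put $\lambda=\lambda_{*^k}\leq\rho^k$. The left sides of the triangles in the row $*^k$ show that $\G\supset\lambda\Omega_k\times[0,\lambda]$. Lemma \ref{twobounds}(b), with $r=\lambda$ and $s=2\lambda/n$, gives $n\leq Cn^{1-\theta}$. For large $n$, this contradicts $\theta>0$.

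\subsection{The case $\omega^3=\omega+1$}
Here $\omega=1.32471\ldots$ is a Pisot number, and $1-\rho=\rho^5$. The ratios are powers of $1/\omega$, and the translations lie in $\mathbb Z[\omega]^2$. So $\G$ is of finite type by the Pisot criterion of Ngai and Wang \cite{NW}.

We have $(1-\rho)^{2/5}+\rho^{2/5}/2>0.569+0.446>1$. Thus Lemma \ref{twobounds}(a) gives
\begin{equation}\label{theta}
\theta>2/5.
\end{equation}
We will contradict this by finding many horizontal segments in $\G$.

Let $L_k=\max\Omega_k=\omega^{k+4}-\omega^4$. Define
\[(a_1,\delta_1)=(\omega^3,\omega^{-3}),\qquad(a_2,\delta_2)=(1,\omega^{-2}),\qquad\kappa_i=\omega^4+2a_i-\delta_i.\]
Then $\kappa_1<7.3$ and $\kappa_2<4.6$.

\begin{lemma}\label{gaps}
For $k\geq5$ and $i=1,2$, the set $\Omega_k$ contains $a_i$ and $L_k-a_i$, and its gaps between these two points are at most $\delta_i$.
\end{lemma}
\begin{proof}
The set $\Omega_k$ is symmetric about $L_k/2$. The set $\Omega_3$ contains
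\[1,\quad\omega,\quad\omega^2,\quad1+\omega,\quad1+\omega^2,\quad\omega+\omega^2=L_3-1,\]
with gaps $\omega^{-4},\omega^{-3},\omega^{-2},\omega^{-3},\omega^{-4}$. The set $\Omega_5$ contains
\[\omega^3,\quad1+\omega^2,\quad\omega^4,\quad1+\omega^3,\quad\omega+\omega^3,\quad1+\omega^4,\quad\omega+\omega^4,\quad\omega^2+\omega^4,\]
with gaps $\omega^{-3},\omega^{-4},\omega^{-5},\omega^{-4},\omega^{-3},\omega^{-4},\omega^{-3}$, and the last point exceeds $L_5/2$. This proves the claim for $(k,i)=(3,2)$ and $(5,1)$.

Since $\Omega_{k+1}=\Omega_k\cup(\Omega_k+\omega^k)$, the claim passes from $k$ to $k+1$ if $\omega^k\leq L_k-2a_i+\delta_i$, that is, if $(\omega^4-1)\omega^k\geq\kappa_i$. This holds for $i=2$, $k\geq3$, and for $i=1$, $k\geq5$.
\end{proof}

Say that $u$ is \emph{$i$-good on $[x,x']$} if $x,x'\in P_u$ and the gaps of $P_u$ between them are at most $\delta_i\lambda_u$. Suppose that this holds. Let $u'=u0*^k$ with $k\geq5$, so that $\lambda_u=\omega^{k+5}\lambda_{u'}$. By \eqref{rows} and Lemma \ref{gaps}, $u'$ is $j$-good on
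\[[x+a_j\lambda_{u'},\ x'+(L_k-a_j)\lambda_{u'}],\]
provided that $\delta_i\omega^{k+5}\leq L_k-2a_j+\delta_j$. This condition reads $\omega^{k+1}\geq\kappa_j$ for $i=1$, and $\omega^{k-1}\geq\kappa_j$ for $i=2$. Since $\omega^6>5.4$ and $\omega^8>9.4$, we may pass
\[1\to1\ \text{ if }k\geq7,\qquad1\to2\ \text{ if }k\geq5,\qquad2\to1\ \text{ if }k\geq9.\]

Let $\mathcal B$ consist of the words
\[*^k0\quad(7\leq k\leq100),\qquad *^j0*^k0\quad(j\in\{5,6\},\ 9\leq k\leq100).\]
Let $\mathcal H$ be the set of heights coded by the infinite words $*^70v_1v_2\cdots$, with $v_n\in\mathcal B$.

Put $\lambda=\lambda_{*^7}$. The word $*^7$ is $1$-good on $[\omega^3\lambda,(L_7-\omega^3)\lambda]$, and $L_7-\omega^3>10$. Each of the infinite words above is built from $*^7$ by permitted steps. Along them the right end of the good interval never moves left, and the left end stays below $\omega^3\lambda/(1-\rho^{10})<3\lambda$. The gaps tend to $0$, and $\G$ is closed. Therefore
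\[[3\lambda,10\lambda]\times\mathcal H\subset\G.\]

No word of $\mathcal B$ is a prefix of another, so the intervals $J_v$, $v\in\mathcal B$, have disjoint interiors. Thus $\mathcal H$ is a scaled copy of a self-similar set satisfying the open set condition. With $t=\rho^{3/5}>0.844$, we have
\[\sum_{v\in\mathcal B}\rho_v^{3/5}=\sum_{k=7}^{100}t^{k+5}+(t^{10}+t^{11})\sum_{k=9}^{100}t^{k+5}>0.83+0.33\cdot0.59>1.\]
Hence $\dim_H\mathcal H>3/5$. For small $s$, the set $\mathcal H$ therefore contains at least $s^{-3/5}$ points that are pairwise at least $s$ apart. It lies in an interval of length $\rho^{12}<7\lambda$. Lemma \ref{twobounds}(b), with $r=7\lambda$, gives $s^{-3/5}\leq Cs^{\theta-1}$. So $\theta\leq2/5$, contrary to \eqref{theta}. This completes the proof of Theorem \ref{thmB}.\qed

\end{document}
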